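\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Crystals and pursuit curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

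\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field. By letting each point of the building run towards its image under Frobenius, we retract the crystals of a $G$-isocristal onto the skeleton of Cornut and Nicole, and we determine the sections of this retraction. This gives a Bruhat--Tits stratification of every affine Deligne--Lusztig variety. The strata are canonical and smooth, and a product formula builds them from classical Deligne--Lusztig varieties and open subsets of Schubert cells.
\end{abstract}

\maketitle

\section{Introduction}

The crystals of given Hodge type in an isocrystal with $G$-structure are the points of an affine Deligne--Lusztig variety. These varieties govern the isogeny classes in the reduction of Shimura varieties. Cornut and Nicole \cite{CN} regard them as tubes around a skeleton, the set of points of the building that Frobenius displaces least. They identify the skeleton with the building of the automorphism group $J$ of the isocrystal, and they leave open the description of the sections of the tube. The guiding case is that of $\GU(1,n-1)$, where Vollaard and Wedhorn \cite{VW} found a stratification by classical Deligne--Lusztig varieties indexed by the building of $J$.

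Such a \emph{Bruhat--Tits stratification} is known for a short list of data, those that are fully Hodge--Newton decomposable \cite{GH15,GHN19,GHN24}. Some further families are described in \cite{FHI,SV}. Chen and Viehmann \cite{CV} proposed a canonical decomposition in general, which is the Bruhat--Tits stratification in the cases of Coxeter type \cite{Go,Sh2}. Its geometry is known only for particular strata, notably those with parahoric stabilizer in the basic minuscule case \cite{Sh1}, following \cite{Ni}. At Iwahori level, the reduction method of \cite{GH10,He} cuts the variety into iterated $\mathbb{A}^1$- and $\mathbb{G}_m$-bundles over Deligne--Lusztig varieties. These pieces depend on the choice of a reduction tree, and the bundles have been determined under hypotheses of Coxeter type \cite{NSY}.

We construct a Bruhat--Tits stratification for all groups, all isocrystals, all Hodge types and all parahoric levels. Let each point $\xi$ of the building move towards its image $F\xi$ under Frobenius, at a speed equal to their distance. The resulting \emph{pursuit curve} $\xi_t$ approaches the skeleton, and this defines a retraction onto it. Two crystals lie in the same stratum when the relative position of $\xi_t$ and $F\xi_t$ is the same for both at all times. Our main result, Theorem~\ref{thm:main}, says that there are finitely many strata and that the section of a stratum above a point of the skeleton is a smooth affine variety. It gives this variety explicitly, as a twisted product of a classical Deligne--Lusztig variety and of open subsets of Schubert cells.

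It follows that every irreducible component of every affine Deligne--Lusztig variety is birational to the product of an affine space and a component of a classical Deligne--Lusztig variety. It also follows that, for unramified groups, the sections in mixed and in equal characteristic are isomorphic varieties; compare \cite{BC} for a comparison at the level of categories of sheaves. In the cases of Coxeter type we recover the known stratification. All statements concern perfect schemes. We do not claim that the closure of a stratum is a union of strata.

Several ideas are borrowed. He and Nie \cite{HN} used the gradient flow of the displacement function, within one apartment, to study conjugacy classes in affine Weyl groups. Flows attached to nonexpansive maps are a standard tool in CAT(0) spaces \cite[Ch.~4]{Ba}. Lemma~\ref{lem:out} is the B\'edard--Lusztig construction \cite{Lu,GH15}, Lemma~\ref{lem:frames} is close to the computation of automorphism groups in \cite{PWZ}, and the affineness arguments adapt \cite{BR,DM}. The point on which the paper turns is Lemma~\ref{lem:in}: a pursuit curve leaves a facet along the canonical filtration, and it enters from a direction that satisfies an open condition in a Schubert cell.

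\section{Isocrystals}

\subsection{~}
Let $E$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\mathbb{F}_q$. Let $L$ be the completion of its maximal unramified extension, $k$ the residue field of $L$, and $\sigma$ the Frobenius. All schemes are perfect schemes over $k$. A variety is the perfection of a separated $k$-scheme of finite type, and it is called smooth if it is locally the perfection of a smooth scheme. We specify locally closed subschemes by their $k$-points.

\subsection{~}\label{sub:J}
Let $G$ be a connected reductive group over $E$ and let $b\in G(L)$. Put
\[
F=b\sigma\in G(L)\rtimes\langle\sigma\rangle ,\qquad J=\{g\in G(L): gF=Fg\}.
\]
Then $J=J_b(E)$, where $J_b$ is the $E$-form of the centralizer of the Newton morphism $\nu_b$ whose Frobenius is conjugation by $F$. The $G(L)$-conjugacy class of $F$ is determined by the Newton and Kottwitz invariants of $b$ \cite{Ko97,Ko14}.

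\subsection{~}\label{sub:ADLV}
For a parahoric subgroup $K\subset G(L)$, the quotient $G(L)/K$ is an increasing union of projective varieties \cite{PR,Zh,BS}. If $K$ is $\sigma$-stable and $w\in G(L)$, the associated affine Deligne--Lusztig variety is
\[
\{gK: g^{-1}b\sigma(g)\in KwK\}.
\]
The varieties $X_\mu(b)$ and $X(\mu,b)_K$, and hence the perfections of the reduced Rapoport--Zink spaces, are finite unions of these. They are further partitioned into EKOR strata \cite{GH15,HR}.

\subsection{~}\label{sub:DL}
Let $\bar G$ be a connected reductive group over $k$ with a Frobenius $\bar\phi$. Let $Q$ be a parabolic subgroup with unipotent radical $U$ and with a $\bar\phi$-stable Levi factor $\bar M$. By a \emph{Deligne--Lusztig variety} and its cover we mean
\[
Y=\{gQ: g^{-1}\bar\phi(g)\in Q\bar\phi(Q)\},\qquad
\wt Y=\{gU: g^{-1}\bar\phi(g)\in U\bar\phi(U)\}.
\]
Both are smooth, and $\wt Y\to Y$ is an \'etale torsor under $\bar M^{\bar\phi}$.

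\section{Buildings}

\subsection{~}
Let $\I$ be the extended Bruhat--Tits building of $G$ over $L$, with a CAT(0) metric invariant under $G(L)\rtimes\langle\sigma\rangle$. This group also acts on the target $\Omega$ of the Kottwitz homomorphism $\kappa:G(L)\to\Omega$, with $g$ translating by $\kappa(g)$. We attach to every point and facet of $\I$ a label in $\Omega$. The stabilizer in $G(L)$ of a labelled facet $\ff$, or of one of its points, is then exactly the parahoric subgroup $P_\ff$ \cite[Appendix]{PR}. Its orbit is the flag variety $\Fl_\ff=G(L)/P_\ff$.

This is the only use of labels, and we omit them from the notation. Faces, projections, curves and their limits keep the label of the point or facet they start from. A point is often written in place of the facet containing it.

\subsection{~}\label{sub:para}
We recall some facts from \cite{BT}. Fix a $\sigma$-stable apartment $\A$ and let $N\subset G(L)$ be the normalizer of its torus. Each half-apartment is defined by one affine root $a$, with root group $U_a$. The \emph{support} of a facet of $\A$ is its affine span. We write $\ff\leq\fc$ if $\ff$ is a face of $\fc$.

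Let $P_\ff^+$ be the pro-unipotent radical of $P_\ff$ and put $G_\ff=P_\ff/P_\ff^+$. The roots of this reductive group are the affine roots vanishing on $\ff$, and facets with the same support have canonically the same $G_\ff$. The facets $\fc\geq\ff$ correspond to the parabolic subgroups $P_\fc/P_\ff^+$ of $G_\ff$. For $\fc\subset\A$ we identify $G_\fc$ with the Levi factor containing the given torus. Two facets are \emph{opposite at $\ff$} if their parabolic subgroups are opposite.

The projection $\pr_\ff\fg\geq\ff$ is the facet that a segment from $\ff$ to $\fg$ enters first. The sign of a root on it is its sign on $\ff$ if that is nonzero, and its sign on $\fg$ otherwise. The group $P_\ff\cap P_\fg$ is generated by the parahoric subgroup of the torus and the $U_a$ with $a\geq0$ on $\ff\cup\fg$. Its image in $G_\ff$ is the parabolic subgroup of $\pr_\ff\fg$.

\subsection{~}\label{sub:between}
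The relative position $\inv(f,f')$ of two facets, or of two points, is the $G(L)$-orbit of the pair. The orbit $O(\ff,\fg)\subset\Fl_\ff\times\Fl_\fg$ is an \'etale locally trivial bundle over $\Fl_\ff$, whose fibre $P_\ff\cdot\fg$ has dimension
\[
\ell(\ff,\fg)=\#\{a: a|_\ff\geq0>a|_\fg\}.
\]
The map from the loop group to $O(\ff,\fg)$ has \'etale local sections. So every equivariant map from $O(\ff,\fg)$ to a flag variety, such as the projection $\pr$, is a morphism.

If $\ff$ and $\fg$ have the same support, then $P_\ff\cdot\fg$ is the affine space $\prod U_a\cdot\fg$, the product being over the roots just counted. This has the following consequence. Let $\fc,\fd,\fe$ have the same support, and suppose that no root is positive on $\fd$ and negative on both $\fc$ and $\fe$. Then
\begin{equation}\label{eq:between}
(c,d)\in O(\fc,\fd)\ \text{ and }\ (d,e)\in O(\fd,\fe)\quad\Longrightarrow\quad(c,e)\in O(\fc,\fe).
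\end{equation}
Indeed, we may take $(c,d)=(\fc,\fd)$, and the root groups that sweep out $P_\fd\cdot\fe$ all fix $\fc$.

\subsection{~}\label{sub:affine}
A \emph{model} is an element $\phi$ of $N\sigma$. It acts on $\A$ as an affine isometry. For a facet $\ff$ of $\A$ put
\[
X(\phi,\ff)=\{f\in\Fl_\ff:\inv(f,Ff)=\inv(\ff,\phi\ff)\}=\{gP_\ff:g^{-1}Fg\in P_\ff\phi P_\ff\}.
\]
Every variety of \ref{sub:ADLV} has this form. We say that $\fc$ is \emph{aligned} for $\phi$ if $\phi$ preserves its support.

Let $\fc$ be aligned. Then $O(\fc,\phi\fc)$ is affine over $\Fl_\fc$, so its inclusion in $\Fl_\fc\times\Fl_{\phi\fc}$ is an affine morphism. By base change, $X(\phi,\fc)\to\Fl_\fc$ is affine. We use this as follows. Let $\fd$ be opposite to $\fc$ at a face $\ff$, and let $X'\subset X(\phi,\fc)$ be closed. \emph{If $X'\to\Fl_\fc$ lifts to $O(\fc,\fd)$, then $X'\to\Fl_\ff$ is affine.} For the lift is an affine morphism, and $O(\fc,\fd)\to\Fl_\ff$ is a bundle with affine fibre $G_\ff/G_\fc$.

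\subsection{~}\label{sub:zip}
Given $\phi$ and $\ff$, let $Q$ and $Q'$ be the parabolic subgroups of $G_\ff$ attached to $\pr_\ff\phi\ff$ and $\pr_\ff\phi^{-1}\ff$, and let $U$ and $U'$ be their unipotent radicals. Conjugation by $\phi$ induces a Frobenius isogeny $\bar\phi:Q'/U'\to Q/U$. By the description of $P_\ff\cap P_{\phi\ff}$ in \ref{sub:para}, the map $(p,p')\mapsto p\phi p'^{-1}$ gives
\begin{equation}\label{eq:zip}
\begin{gathered}
(G_\ff\times G_\ff)/\mathcal{E}\;\simeq\;P_\ff^+\backslash P_\ff\phi P_\ff/P_\ff^+,\\
\mathcal{E}=\{(p,p')\in Q\times Q':pU=\bar\phi(p'U')\}.
\end{gathered}
\end{equation}
Let $\mathcal{T}_\ff=G(L)/P_\ff^+$ be the tautological $G_\ff$-torsor on $\Fl_\ff$. Above $X(\phi,\ff)$, the map $g\mapsto g^{-1}Fg$ is a morphism from $\mathcal{T}_\ff$ to the variety \eqref{eq:zip}. Its fibre over $\phi$ is
\[
\wt X(\phi,\ff)=\{gP_\ff^+:g^{-1}Fg\in P_\ff^+\phi P_\ff^+\}.
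\]

\subsection{Pursuit curves}
The skeleton $\Min(F)$ is the set of points of $\I$ at which $\dist(\xi,F\xi)$ is minimal. It consists of the fixed points of $F$ if there are any, and otherwise it is the union of the geodesic lines that $F$ translates \cite[II.6.8]{BH}. Cornut and Nicole, who take $E=\mathbb{Q}_p$, identify it with the building of $J_b$.

Write $(1-h)\xi+h\eta$ for the point of parameter $h$ on the segment $[\xi,\eta]$. A \emph{pursuit curve} is a continuous curve $(\xi_t)_{t\geq0}$ in $\I$ such that, for every $t$,
\[
\dist\bigl(\xi_{t+h},\,(1-h)\xi_t+hF\xi_t\bigr)=o(h)\qquad(h\to0^+).
\]

\begin{prop}\label{pro:contract}
The distance between two pursuit curves is a non-increasing function of time. In particular, a pursuit curve is determined by its origin. On $\Min(F)$, pursuit curves exist for all $t\in\mathbb{R}$ and define a flow by isometries.
\end{prop}

\begin{proof}
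By convexity of the metric, the distance between $(1-h)\xi+hF\xi$ and $(1-h)\eta+hF\eta$ is at most $\dist(\xi,\eta)$. So the continuous function $\dist(\xi_t,\eta_t)$ has non-positive upper right derivative everywhere. A point $\zeta\in\Min(F)$ stays still or runs along its axis, and $\zeta_{t+1}=F\zeta_t$. The distance between two such curves is monotone and periodic, hence constant.
\end{proof}

The \emph{Hodge path} of the origin $\xi$ of a pursuit curve is the function
\[
h_\xi:\ t\longmapsto\inv(\xi_t,F\xi_t).
\]

\subsection{The main theorem}
Let $X=X(\phi,o)$, where $\phi$ is a model and $o$ is a point of $\A$. We view $X$ inside the orbit of $o$. For the varieties of \ref{sub:ADLV} one takes for $o$ the barycentre of the facet of $K$.

\begin{thm}\label{thm:main}
For every $b\in G(L)$, the following hold.
\begin{enumerate}
\item Every $\xi\in\I$ is the origin of a pursuit curve, and there is a unique point $r(\xi)\in\Min(F)$ with $\dist(\xi_t,r(\xi)_t)\to0$. The map $r$ is a $J$-equivariant $1$-Lipschitz retraction of $\I$ onto $\Min(F)$.
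\item The Hodge path takes finitely many values on $X$. The strata $X_h=\{\xi\in X:h_\xi=h\}$ are locally closed and $J$-stable, and they refine the EKOR strata.
\item Let $X_h$ be non-empty. Then $r(X_h)$ is a single orbit $J\zeta$, the stabilizer $J_\zeta$ is a parahoric subgroup of $J$, and
\[
X_h=J\times^{J_\zeta}\Sigma,\qquad\text{where }\ \Sigma=X_h\cap r^{-1}(\zeta).
\]
The section $\Sigma$ is a smooth affine variety.
\item There are an affine Deligne--Lusztig variety $Y$ of the reductive quotient of $J_\zeta$, an integer $\delta\geq0$, and a $J_\zeta$-equivariant surjective morphism $\Sigma\to Y$ with irreducible fibres. Every point of $\Sigma$ has a Zariski neighbourhood that is isomorphic over $Y$ to an open subset of $Y\times\mathbb{A}^\delta$.
\item There is an isomorphism over $Y=\wt Y/H_m$
\[
\Sigma\;\simeq\;\bigl(\wt Y\times^{H_m}\wt Z_m\times^{H_{m-1}}\cdots\times^{H_1}\wt Z_1\bigr)/H_0 .
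\]
Here the $H_i$ are finite reductive groups, and $\wt Z_i$ is an \'etale $H_{i-1}$-torsor over a dense open subset of a Schubert cell in a finite-dimensional flag variety. It is given by \eqref{eq:Z} below.
\end{enumerate}
\end{thm}

By a Schubert cell we mean an orbit of a parabolic subgroup. It is irreducible and covered by open subsets isomorphic to an affine space.

\begin{proof}
We compare pursuit curves with those of the models. In the proof, $\phi$ denotes a varying model. The pursuit curve for $\phi$ of a point $x\in\A$ is
\begin{equation}\label{eq:curve}
y(t)=e^{-t}\sum_{n\geq0}\frac{t^n}{n!}\,\phi^nx ,
\end{equation}
an affine combination that makes sense for all real $t$. Let $\ff$ be the facet of $x$. For small $t>0$, the points $y(t)$ and $y(-t)$ lie in facets $\ff^+\geq\ff$ and $\ff^-\geq\ff$, which depend on $\phi$. If $j\geq0$ is the first index with $a(\phi^jx)\neq0$, then
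\begin{equation}\label{eq:signs}
a|_{\ff^+}\ \text{has the sign of}\ a(\phi^jx),\qquad
a|_{\ff^-}\ \text{has the sign of}\ (-1)^ja(\phi^jx).
\end{equation}
If there is no such index, $a$ vanishes on the whole curve. Thus $\ff^+$ and $\ff^-$ have the same support, the intersection of the walls containing the $\phi$-orbit of $x$, and both are aligned.

The first lemma describes how a curve leaves a facet.

\begin{lem}\label{lem:out}
The projection $X(\phi,\ff^+)\to X(\phi,\ff)$ is an immersion. Denote its image by $X^+(\phi,\ff)$. Then $X(\phi,\ff)$ is a finite disjoint union of subsets $X^+(\psi,\ff)$ with $\psi\in\phi\,(N\cap P_\ff)$. Moreover $\ell(\ff^+,\phi\ff^+)\leq\ell(\ff,\phi\ff)$.
\end{lem}

\begin{proof}
Put $\ff_0=\ff$ and $\ff_{i+1}=\pr_{\ff_i}\phi\ff_i$. The sign of $a$ on $\ff_i$ is that of the first nonzero term among $a(x),\dots,a(\phi^ix)$, so this sequence ends at $\ff^+$. For any facet $f$ of $\I$, define $f_i$ and $f^+$ in the same way using $F$.

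Let $c\in X(\phi,\ff_{i+1})$ and let $f\in\Fl_{\ff_i}$ be its face. The triple $(c,f,Ff)$ is conjugate to $(\ff_{i+1},\ff_i,\phi\ff_i)$, so $f\in X(\phi,\ff_i)$ and $c=\pr_fFf$. Since $f\mapsto\pr_fFf$ is a morphism on $X(\phi,\ff_i)$, the projection $X(\phi,\ff_{i+1})\to X(\phi,\ff_i)$ is an immersion. This proves the first claim and shows that
\begin{equation}\label{eq:EKOR}
X^+(\phi,\ff)=\{f\in\Fl_\ff:\inv(f^+,Ff^+)=\inv(\ff^+,\phi\ff^+)\}.
\end{equation}
Two such sets are therefore equal or disjoint.

Let $f\in X(\phi,\ff)$. By the Bruhat decomposition there are $g\in G(L)$ and a model $\psi$ such that $g^{-1}f=\ff$, the facet $\fc=g^{-1}f^+$ lies in $\A$, and $g^{-1}Fg\in\psi P_\fc$. Then $g^{-1}Fg$ and $\psi$ agree on the closure of $\fc$, whence $f\in X^+(\psi,\ff)$. As $\psi\in P_\ff\phi P_\ff$, conjugation by $N\cap P_\ff$ brings $\psi$ into $\phi\,(N\cap P_\ff)$. Only its class modulo the parahoric subgroup of the torus matters, and there are finitely many such classes.

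Finally, a root counted by $\ell(\ff^+,\phi\ff^+)$ has $a(x)>0$, and its first nonzero value $a(\phi^jx)$ with $j\geq1$ is negative. Then $a'=a\circ\phi^{j-1}$ is counted by $\ell(\ff,\phi\ff)$. It determines $a$, because $j-1$ is the least $i\geq0$ with $a'(\phi^{-i}x)\neq0$.
\end{proof}

The sets \eqref{eq:EKOR} are the EKOR strata, in their description by B\'edard sequences \cite[\S3]{GH15}. Since $\ff^+$ is aligned, $\bar\phi$ is a Frobenius of $G_{\ff^+}$. Let $H(\phi,\ff)\subset G_{\ff^+}\subset G_\ff$ be its finite group of fixed points. It depends only on $\phi$ and the support of $\ff^+$. By \eqref{eq:zip} it acts on the right on each $\wt X(\phi,\ff_i)$ and on $\wt X(\phi,\ff^-)$.

For two models $\phi,\psi$ and facets $\ff\leq\fc$, define
\begin{equation}\label{eq:Z}
\wt Z(\psi,\ff;\phi,\fc)=\{p\in P_\ff/P_\fc^+:\ p^{-1}\psi p\in P_\fc^+\phi P_\fc^+\}.
\end{equation}
The group $H(\psi,\ff)$ acts on this variety on the left, and $H(\phi,\fc)$ acts on the right.

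\begin{lem}\label{lem:frames}
\begin{enumerate}
\item[(a)] If $\fc$ is aligned, $\wt X(\phi,\fc)\to X(\phi,\fc)$ is an \'etale torsor under $H(\phi,\fc)$.
\item[(b)] If $\fg$ is $\pr_\ff\phi\ff$ or $\pr_\ff\phi^{-1}\ff$, then $\wt X(\phi,\ff)\to\wt X(\phi,\fg)$ is a torsor under the group $U\cap U'$ of \ref{sub:zip}.
\item[(c)] Let $S\subset X^+(\psi,\ff)$ be an affine subvariety, let $H=H(\psi,\ff)$, and let $\wt S\to S$ be the $H$-torsor given by \textup{(a)}. There is an isomorphism $\mathcal{T}_\ff|_S\simeq\wt S\times^HG_\ff$ under which, for all $\phi$ and $\fc\geq\ff$, the preimage of $S$ in $\wt X(\phi,\fc)$ becomes $\wt S\times^H\wt Z(\psi,\ff;\phi,\fc)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Here $Q=Q'=G_\fc$. By Lang's theorem, $G_\fc$ acts transitively on \eqref{eq:zip} by conjugation, and the stabilizer of $\phi$ is $H(\phi,\fc)$.

(b) Take $\fg=\pr_\ff\phi\ff$, so that $P_\fg^+/P_\ff^+=U$. The preimage of $\wt X(\phi,\fg)$ in $\mathcal{T}_\ff$ is a $U$-torsor, and it maps equivariantly to the subset $U\phi U$ of \eqref{eq:zip}. In \eqref{eq:zip} we have $u\phi=\phi$ for $u\in U$. So $U\phi U=\phi U$, and conjugation by $U$ acts on this set by right translation. The action is transitive and the stabilizer of $\phi$ is $U\cap U'$, which gives the claim. For the other facet, exchange left and right, and $U$ and $U'$.

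(c) Consider the tower $\wt X(\psi,\ff_0)\to\wt X(\psi,\ff_1)\to\cdots\to\wt X(\psi,\ff^+)$. By (b), each step is an $H$-equivariant torsor under a group of the form $U\cap U'$. Filter this group by the weights of a cocharacter defining $Q$. The graded pieces are linear representations of $G_{\ff^+}$, hence of $H$. After twisting by $\wt S$ they become vector bundles on $S$, which have no $H^1$. We can therefore lift $\wt S$ step by step to an $H$-equivariant morphism $g:\wt S\to\wt X(\psi,\ff)$. The required isomorphism is $(s,p)\mapsto g(s)p$. Since $P_\ff^+$ is normal in $P_\ff$ and contained in $P_\fc^+$, the point $g(s)p$ lies in $\wt X(\phi,\fc)$ exactly when $p$ satisfies \eqref{eq:Z}.
\end{proof}

The next lemma describes how a curve enters a facet. Put
\[
\delta(\phi,\ff)=\#\{a:\ a|_\ff=0,\ \ a|_{\phi^{-1}\ff}\geq0>a|_{\ff^-}\}.
\]

\begin{lem}\label{lem:in}
Let $\pi:X(\phi,\ff^-)\to X(\phi,\ff)$ be the projection.
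\begin{enumerate}
\item[(a)] The morphism $\pi$ is affine.
\item[(b)] Its fibre over $f$ is open in an orbit of $P_f\cap P_{F^{-1}f}$. This orbit is a Schubert cell of dimension $\delta(\phi,\ff)$ in a flag variety of $G_f$.
\item[(c)] $\ell(\ff^-,\phi\ff^-)=\ell(\ff,\phi\ff)+\delta(\phi,\ff)$.
\item[(d)] If $\delta(\phi,\ff)=0$, then $\pi$ is an isomorphism onto $X^+(\phi,\ff)$, and it lifts to an isomorphism of $H(\phi,\ff)$-torsors $\wt X(\phi,\ff^-)\simeq\wt X(\phi,\ff^+)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\fc=\ff^-$ and $\fd=\pr_\ff\phi\fc$. If $a$ vanishes on $\ff$ but not on $\fc$, then passing from $a$ to $a\circ\phi$ lowers the index $j$ of \eqref{eq:signs} by one. So $a$ has opposite signs on $\fc$ and $\phi\fc$. In other words,
\begin{equation}\label{eq:opp}
\fd\ \text{is opposite to}\ \fc\ \text{at}\ \ff .
\end{equation}

(a) By \eqref{eq:opp}, the map $c\mapsto(c,\pr_{\pi(c)}Fc)$ lifts $X(\phi,\fc)$ to $O(\fc,\fd)$. Apply \ref{sub:affine}.

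(b) Let $C$ be the set of $c\geq f$ with $\inv(f,Fc)=\inv(\ff,\phi\fc)$. It contains the fibre. Its defining condition can be rewritten as $\inv(F^{-1}f,c)=\inv(\phi^{-1}\ff,\fc)$, so $C$ is one orbit of $P_f\cap P_{F^{-1}f}$. It is a translate of $Q'\cdot\fc$, which has dimension $\delta(\phi,\ff)$.

On $C$, the facet $d=\pr_fFc$ depends algebraically on $c$, and $(d,Fc)\in O(\fd,\phi\fc)$. A root positive on $\fd$ is positive on $\fc$ or on $\phi\fc$. By \eqref{eq:between}, $c$ lies in $X(\phi,\fc)$ if and only if $(c,d)\in O(\fc,\fd)$. By \eqref{eq:opp} this says that two parabolic subgroups of $G_f$ are opposite, which is an open condition.

(c) By \eqref{eq:opp}, a root negative on $\phi\fc$ is non-negative on $\fc$ if and only if it is non-negative on $\ff$. Hence
\[
\ell(\fc,\phi\fc)=\ell(\ff,\phi\fc)=\ell(\phi^{-1}\ff,\fc)=\ell(\phi^{-1}\ff,\ff)+\delta(\phi,\ff),
\]
and $\ell(\phi^{-1}\ff,\ff)=\ell(\ff,\phi\ff)$.

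(d) The hypothesis says that $\fc=\pr_\ff\phi^{-1}\ff$. In particular, a root that vanishes at two consecutive points of the $\phi$-orbit of $x$ vanishes on the whole orbit. So $j\leq1$ in \eqref{eq:signs}, and $\ff^+=\pr_\ff\phi\ff$ is opposite to $\fc$. Thus $U\cap U'=1$, and Lemma~\ref{lem:frames}(b) gives equivariant isomorphisms $\wt X(\phi,\ff^-)\simeq\wt X(\phi,\ff)\simeq\wt X(\phi,\ff^+)$ over $\Fl_\ff$.
\end{proof}

We now construct the pursuit curve of a point $\xi\in X^+(\phi,x)$. The analytic curve \eqref{eq:curve} meets the walls that do not contain it at a discrete set of positive times $t_1<t_2<\cdots$, which may be finite or empty. Between these times it stays in aligned facets. Call $t_i$ a \emph{break} if $\delta(\phi,y(t_i))>0$.

Choose $g$ with $\xi=gx$ and $g^{-1}Fg\in\phi P_{x^+}$. Then $g^{-1}Fg$ agrees with $\phi$ on the closure of $x^+$. So $\xi_t=g\,y(t)$ is a pursuit curve for $t\leq t_1$, with Hodge path $\inv(y(t),\phi y(t))$. The map $\xi\mapsto\xi_{t_1}$ is
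\[
X^+(\phi,x)\simeq X(\phi,x^+)=X(\phi,y(t_1)^-)\stackrel{\pi}{\longrightarrow}X(\phi,y(t_1)).
\]
If $t_1$ is not a break, this is an isomorphism onto $X^+(\phi,y(t_1))$, and we continue with the same model. If no break occurs, we obtain the curve for all time.

Otherwise we reach the first break, at a point $x'$ of the model curve. At that time $\xi_t$ lies in one of the finitely many strata $X^+(\psi,x')$ of $X(\phi,x')$. Write $\ell^+(\phi,x)=\ell(x^+,\phi x^+)$. By Lemmas~\ref{lem:out} and~\ref{lem:in}(c), this number does not increase along the model curve, and
\[
\ell^+(\psi,x')\leq\ell(x',\psi x')=\ell(x',\phi x')\leq\ell^+(\phi,x)-\delta(\phi,x').
\]
By induction on $\ell^+$, every point of $\I$ has a pursuit curve defined for all $t\geq0$.

Fix a representative $\psi$ for each stratum in Lemma~\ref{lem:out}. The same induction shows that each $\xi\in X$ follows one of finitely many \emph{itineraries}
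\begin{equation}\label{eq:itin}
(\phi_0,x_0),\ (\phi_1,x_1),\ \dots,\ (\phi_m,x_m).
\end{equation}
Here $x_0=o$, the point $x_i$ is the first break point of the curve of $(\phi_{i-1},x_{i-1})$, the model $\phi_i$ lies in $\phi_{i-1}(N\cap P_{x_i})$, and the curve of $(\phi_m,x_m)$ has no break. Pursuit from one break to the next is a $J$-equivariant affine morphism
\[
\pi_i:X^+(\phi_{i-1},x_{i-1})\longrightarrow X(\phi_{i-1},x_i)\supset X^+(\phi_i,x_i).
\]
The points with a given itinerary are obtained by taking successive preimages, so they form a locally closed $J$-stable set.

The itinerary determines the Hodge path. Conversely, for $s$ slightly larger than $t$, the point $\xi_s$ lies in the facet $\xi_t^+$. By \eqref{eq:EKOR}, the Hodge path therefore determines the EKOR stratum of every $\xi_t$, and hence the itinerary. This proves (2).

It remains to see what happens after the last break.

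\begin{lem}\label{lem:end}
Suppose that the curve of $(\phi,x)$ has no break. Then $X^+(\phi,x)$ is empty unless $F$ is conjugate to $\phi$. If $F=\phi$, there is a point $z\in\Min(F)$, with parahoric stabilizer $J_z$, such that
\[
X^+(\phi,x)\simeq J\times^{J_z}Y
\]
for an affine Deligne--Lusztig variety $Y$ of the reductive quotient of $J_z$. The $H(\phi,x)$-torsor restricts to $\wt Y$ on $Y$, and $\dist(\xi_t,z_t)\to0$ for all $\xi\in Y$.
\end{lem}

\begin{proof}
Let $w$ be the linear part of $\phi$. Write $x=z+v_1+\dots+v_n$, where $\phi z=z+\nu$ with $w\nu=\nu$, and where $v_j\neq0$ lies in the real eigenspace of $w$ for $e^{\pm i\theta_j}$, with $0<\theta_1<\dots<\theta_n\leq\pi$. Then $z\in\Min(\phi)$, and
\[
y(t)=z+t\nu+v_1(t)+\dots+v_n(t),\qquad v_j(t)=e^{t(w-1)}v_j .
\]
The vector $v_j(t)$ lies in the span $\Pi_j$ of $v_j$ and $wv_j$. It has length $e^{-t(1-\cos\theta_j)}|v_j|$ and turns at speed $\sin\theta_j$. Put $D=z+\mathbb{R}\nu$.

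Call $t$ \emph{good} if $|a(z+t\nu)|\geq\epsilon$ for all roots $a$ that do not vanish on $D$, and $|\vec a(v_j(t))|\geq\epsilon|v_j(t)|$ whenever the linear part $\vec a$ does not vanish on $\Pi_j$. The upper density of the remaining times tends to $0$ with $\epsilon$. So we may fix $\epsilon>0$ such that there are arbitrarily large good times. For a large good $t$, let $\fe_j$ be the facet of $z+t\nu+v_1(t)+\dots+v_j(t)$. The sign of $a$ on $\fe_j$ is that of the first nonzero term among $a(z+t\nu),\vec a(v_1(t)),\dots,\vec a(v_j(t))$. Hence $\fe_0\leq\dots\leq\fe_n$. The walls containing $\fe_j$ are those containing $D+\Pi_1+\dots+\Pi_j$, so each $\fe_j$ is aligned. Pursuit up to time $t$, followed by the projections, gives
\begin{equation}\label{eq:tower}
X^+(\phi,x)\simeq X(\phi,\fe_n)\to\cdots\to X(\phi,\fe_1)\to X(\phi,\fe_0).
\end{equation}

\emph{The base of \eqref{eq:tower}.} Put $P=P_{\fe_0}$ and $z'=z+t\nu$. We claim that every $F'=p\phi p'\in P\phi P$ is $P$-conjugate to $\phi$. This is a form of He's result on straight elements \cite{He}, and it has a short metric proof.

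Suppose first that $\nu\neq0$. The group $P$ fixes a neighbourhood of $z'$ in $D$. So the segments from $z'$ to $F'z'$ and to $F'^{-1}z'$ start along $D$ in opposite directions. The segments $[F'^iz',F'^{i+1}z']$ therefore form a geodesic line, which shares a segment with $D$. As $L$ is complete, this line lies in an apartment, and an element of $P$ moves it to $D$. After conjugation, $F'\phi^{-1}$ fixes $D$ pointwise. For $\nu=0$ this holds from the start.

Let $M$ be the Levi subgroup centralizing $\nu$. The elements of $\ker\kappa$ that fix $D$ form the parahoric subgroup $M(L)\cap P$ of $M(L)$ \cite[Lemma 4.1.1]{HRo}, whose reductive quotient is $G_{\fe_0}$. It is normalized by $\phi$, and Lang's theorem in this connected pro-algebraic group proves the claim.

Thus $X(\phi,\fe_0)$ is empty unless $F$ is conjugate to $\phi$. Assume from now on that $F=\phi$. Then $M$ is the centralizer of the Newton morphism, and $X(\phi,\fe_0)=J/(J\cap P)$. An element of $J$ that fixes one point of $D$ fixes all of $D$. So $J\cap P=J_z=(M(L)\cap P)^\phi$, and by \ref{sub:J} this is a parahoric subgroup of $J$ with reductive quotient $(G_{\fe_0},\bar\phi)$. Bounded subsets of $J/J_z$ are finite, so $X(\phi,\fe_0)$ is discrete. By \eqref{eq:zip}, the fibre of \eqref{eq:tower} over the base point is the Deligne--Lusztig variety $Y$ of $G_{\fe_0}$ for the parabolic subgroup of $\fe_n$, and its preimage in $\wt X(\phi,\fe_n)$ is $\wt Y$.

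\emph{Affineness of $Y$.} By Lemma~\ref{lem:frames}(c), the map $X(\phi,\fe_j)\to X(\phi,\fe_{j-1})$ is \'etale locally trivial. It suffices to show that its fibre $Y_j$ is affine. Put $u=v_j(t)$, and write $Q_v$ for the parabolic subgroup of $G_{\fe_{j-1}}$ defined by a vector $v$. Then $Y_j$ consists of the parabolic subgroups $R$ such that $(R,\bar\phi R)$ is conjugate to $(Q_u,Q_{wu})$.

Let $s$ be the integer with $s\theta_j\leq\pi<(s+1)\theta_j$. The vector $-u$ is a non-negative combination of $w^su$ and $w^{s+1}u$, so $Q_{w^su}\cap Q_{w^{s+1}u}\subset Q_{-u}$. The pair $(\bar\phi^sR,\bar\phi^{s+1}R)$ thus determines algebraically a parabolic subgroup $R^-$ such that $(\bar\phi^sR,R^-)$ is conjugate to $(Q_{w^su},Q_{-u})$. The vectors $u,wu,\dots,w^su,-u$ lie in this order on a half-circle, and the same roots vanish on each of them. Applying \eqref{eq:between} along $R,\bar\phi R,\dots,\bar\phi^sR,R^-$ shows that $R^-$ is opposite to $R$. By \ref{sub:affine}, $Y_j$ is affine.

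\emph{Convergence.} For $\xi\in X^+(\phi,x)$ and a large good $t$, let $\gamma_tJ_z$ be the image of $\xi$ under \eqref{eq:tower}. Then $\dist(\xi_t,(\gamma_tz)_t)=\eta(t)$, where $\eta(t)=|\sum_jv_j(t)|$ decreases to $0$. For a good $t'>t$, Proposition~\ref{pro:contract} gives $\dist(\gamma_tz,\gamma_{t'}z)\leq2\eta(t)$. The orbit $G(L)z$ is uniformly discrete in $\I$, and both points carry the label of $\xi$. So $\gamma_{t'}z=\gamma_tz$ once $t$ exceeds a bound independent of $\xi$, and we choose $t$ beyond that bound. For $\xi\in Y$ we get $\dist(\xi_{t'},z_{t'})=\eta(t')$ at all good $t'>t$, and this distance is monotone.
\end{proof}

Every pursuit curve ends in the situation of Lemma~\ref{lem:end}. With Proposition~\ref{pro:contract} this gives the existence and uniqueness of $r(\xi)$, and the formula $r(\xi_t)=r(\xi)_t$. Moreover
\[
\dist(r(\xi),r(\xi'))=\lim_{t\to\infty}\dist(\xi_t,\xi'_t)\leq\dist(\xi,\xi').
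\]
This proves (1).

Let $X_h$ be non-empty, with itinerary \eqref{eq:itin}. After conjugation we may assume that $F=\phi_m$. Let $\Sigma_m\simeq Y$ be the fibre given by Lemma~\ref{lem:end}, and put $\Sigma_{i-1}=\pi_i^{-1}(\Sigma_i)$. Let $\zeta=z_{-\tau}$, where $\tau$ is the time of the last break, and $\tau=0$ if $m=0$. Then $J_\zeta=J_z$, the section is $\Sigma=\Sigma_0$, and $X_h=J\times^{J_\zeta}\Sigma$. Each $\Sigma_i$ is affine, because $Y$ and the $\pi_i$ are.

Put $H_i=H(\phi_i,x_i)$. It is the group of rational points of the Levi subgroup $G_i\subset G_{x_i}$ attached to the support of the $i$-th model curve. Put also
\[
\wt Z_i=\wt Z(\phi_i,x_i;\phi_{i-1},x_i^-),\qquad Z_i=\wt Z_i/H_{i-1},
\]
where $x_i^-$ is taken for $\phi_{i-1}$. Lemmas~\ref{lem:frames}(c) and~\ref{lem:in}(d) give $H_{i-1}$-equivariant isomorphisms
\begin{equation}\label{eq:step}
\wt\Sigma_{i-1}\simeq\wt\Sigma_i\times^{H_i}\wt Z_i .
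\end{equation}
By Lemma~\ref{lem:in}(b), applied with $\phi_i$ in place of $F$, the variety $Z_i$ is open in a Schubert cell $C_i$ of dimension $\delta_i=\delta(\phi_{i-1},x_i)$. It is non-empty because $X_h$ is. This proves (5).

For (4), we first show by descending induction that the $G_i$-torsor $\wt\Sigma_i\times^{H_i}G_i$ on $\Sigma_i$ is Zariski locally trivial. For $i=m$, it is the restriction of the Levi torsor on a flag variety of $G_{\fe_0}$, and such a torsor is trivial on the translates of the big cell. Suppose the claim holds for $i$. By Lemma~\ref{lem:frames}(c), $\mathcal{T}_{x_i}$ is then Zariski locally trivial on $\Sigma_i$. So the $G_{i-1}$-torsor on $\Sigma_{i-1}$ is locally pulled back from the Levi torsor on a flag variety of $G_{x_i}$, and the claim holds for $i-1$.

The parabolic subgroup of which $C_i$ is an orbit contains $G_i$. Hence $\wt\Sigma_i\times^{H_i}C_i$ is a Zariski locally trivial bundle over $\Sigma_i$ with fibre $C_i$. By \eqref{eq:step}, $\Sigma_{i-1}$ is an open subset of it that meets every fibre. This proves (4), with $\delta=\delta_1+\dots+\delta_m$. It also shows that $\Sigma$ is smooth, which completes (3) and the proof of the theorem.
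\end{proof}

The proof also tells us which strata occur. The list of possible itineraries does not depend on $b$. An itinerary occurs for $b$ if and only if all its $\wt Z_i$ are non-empty and $b\sigma$ is conjugate to $\phi_m$.

\subsection{Components, functoriality and change of field}

\begin{cor}
Let $X'$ be a locally closed finite union of EKOR strata, for instance $X_\mu(b)$ or $X(\mu,b)_K$. Every irreducible component of $X'$ has a smooth affine dense open subset that is a connected component of a stratum $X_h$. It is birational to $Y^\circ\times\mathbb{A}^\delta$, where $Y^\circ$ is a connected component of a Deligne--Lusztig variety.
\end{cor}

\begin{proof}
The generic point of the component lies in a connected component of one of the finitely many $X_h$. That set is irreducible and locally closed, hence open and dense in the given component. Apply parts (3) and (4) of the theorem.
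\end{proof}

\begin{cor}\label{cor:funct}
Let $(\I',F')$ come from a second pair $(G',b')$. Let $\rho:\I\to\I'$ be a Lipschitz map that respects the barycentres $(1-h)\xi+h\eta$ and satisfies $\rho F=F'\rho$. Then $\rho(\xi_t)=\rho(\xi)_t$ and $\rho\circ r=r'\circ\rho$.
\end{cor}

\begin{proof}
The image of a pursuit curve is a pursuit curve. A point $\zeta$ lies in $\Min(F)$ if and only if it is the midpoint of $F^{-1}\zeta$ and $F\zeta$, so $\rho$ also preserves skeleta.
\end{proof}

\begin{cor}
Let $E$ and $E'$ be local fields, of any characteristics, with the same residue field. Let $G$ and $G'$ be unramified groups over them with the same based root datum and the same action of Frobenius on it. Let $b$ and $b'$ have the same Newton and Kottwitz invariants. Then the strata of corresponding affine Deligne--Lusztig varieties, at any parahoric level, are in natural bijection, and corresponding sections are isomorphic.
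\end{cor}

\begin{proof}
Write $G_L=\mathbf{G}_L$, where $\mathbf{G}$ is a pinned split group over $\mathbb{Z}$ with torus $\mathbf{T}$ and normalizer $\mathbf{N}$. The group $X_*(\mathbf{T})\rtimes\mathbf{N}(\mathbb{Z})$ maps to $N$ by $(\lambda,n)\mapsto\varpi^\lambda n$, and it surjects onto the Iwahori--Weyl group. So all models may be chosen of the form $\varpi^\lambda n\sigma$. The apartment, its walls, the list of itineraries and the invariants of $\phi_m$ are then independent of $E$.

Identify $G_\ff$ with the subgroup of $\mathbf{G}_k$ generated by $\mathbf{T}_k$ and the relevant root groups, sending $u_\alpha(\varpi^jc)$ to $u_\alpha(\bar c)$ when $\alpha+j$ vanishes on $\ff$. To obtain this map, choose a rational point $\lambda/e$ of $\ff$, use $\lambda(\varpi^{1/e})$ to conjugate $P_\ff$ into $\mathbf{G}(\mathcal{O}_L[\varpi^{1/e}])$, and reduce. The inclusions $G_\fc\subset G_\ff$ become inclusions of subgroups of $\mathbf{G}_k$. For $\phi=\varpi^\lambda n\sigma$, the isogeny $\bar\phi$ is induced by the endomorphism $\mathrm{Int}(n)\circ\sigma$ of $\mathbf{G}_k$. So the groups $H_i$ and $\mathcal{E}$ and the variety $\wt Y$ do not depend on $E$.

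Finally, let $\psi=\phi n'$ with $n'\in N\cap P_\ff$, and put $U_\fc=P_\fc^+/P_\ff^+$. By \eqref{eq:zip},
\[
\wt Z(\psi,\ff;\phi,\fc)=\{p\in G_\ff/U_\fc:\ (p^{-1},p^{-1}n'^{-1})\in(U_\fc\times U_\fc)\,\mathcal{E}\}.
\]
So the $\wt Z_i$, with their two actions, do not depend on $E$ either. The same itineraries therefore occur for $b$ and $b'$, and part (5) of the theorem identifies the sections.
\end{proof}

\begin{rmk}
Let $\fa$ be a $\sigma$-stable alcove with $o$ in its closure. The EKOR strata are indexed by the elements $w$ of the Iwahori--Weyl group with $\pr_o(w\fa)=\fa$, and we take $\phi=w\sigma$. Then $o^+\leq\fa$, and $\phi$ preserves the chamber containing $\fa$ for the walls through $o^+$. For each facet $\fc$ with the same support as $o^+$, the number $\ell(\fc,\phi\fc)$ is therefore the gallery distance from $\pr_\fc\fa$ to its image under $\phi$. This is the length of a $\sigma$-conjugate of $w$, and it is $\ell(w)$ for $\fc=o^+$.

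If $w$ has minimal length in its $\sigma$-conjugacy class, there can thus be no break, and the EKOR stratum is a single $X_h$. This applies to all the basic strata in the cases of Coxeter type \cite{GH15,GHN24}. There the connected components of the $X_h$ are exactly the Bruhat--Tits strata, and in particular those of \cite{VW}.
\end{rmk}

\section{Example: $\GL_n$}

The building of $\GL_n$ is the space of norms $\alpha$ on $L^n$, where $|\varpi|=q^{-1}$ and $F\alpha=\alpha\circ F^{-1}$. Direct sums, duals, tensor products and exterior powers of norms satisfy the hypotheses of Corollary~\ref{cor:funct}. So $r$ attaches to every crystal a norm in the skeleton, compatibly with all these operations.

A point $x\in\mathbb{R}^n$ of the standard apartment is the diagonal norm with $\alpha(e_i)=q^{x_i}$. Up to units, a model is given by a permutation $s$ and integers $m_i$, with $\phi e_{s(i)}=\varpi^{m_i}e_i$. Its pursuit equation is
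\[
\dot x_i=x_{s(i)}+m_i-x_i .
\]
We may picture $n$ particles on $\mathbb{R}/\mathbb{Z}$, with particle $i$ chasing particle $s(i)$. The walls correspond to collisions. The velocities $\dot x_i$ are the Hodge slopes of the norm, and by \eqref{eq:curve} their later values are convex combinations of permutations of their earlier ones. Along any pursuit curve, the Hodge polygon therefore rises continuously to the Newton polygon. This refines Mazur's inequality.

Suppose that exactly two particles coincide, that they have different velocities, and that their pursuers also have different velocities. If the faster particle has the faster pursuer, then $\delta=0$ and nothing happens. Otherwise there is a break with $\delta=1$, and it has two outcomes. The variety $Z$ is the projective line with the points $\pr_x\psi x$ and $\pr_x\psi^{-1}x$ removed. If the pursuers keep their targets, the two points are equal and $Z=\mathbb{A}^1$. If the pursuers exchange targets, they are distinct and $Z=\mathbb{G}_m$. This is the elementary step of the reduction method \cite{GH10}. Lemma~\ref{lem:in} also treats multiple and tangential collisions, and packets of particles that travel together, which is what a canonical construction at arbitrary level requires.

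Take $n=2$ and Hodge slopes $(d,-d)$ with $d\geq1$. There are two EKOR strata. For $s=1$ the curve is an axis. For $s\neq1$ we have $x_1-x_2=d(1-e^{-2t})$, and there are $d-1$ breaks. If the targets are never exchanged, the isocrystal is trivial, and the section is a tower of $d-1$ affine lines over $Y=\mathbb{P}^1\smallsetminus\mathbb{P}^1(\mathbb{F}_q)$. If they are exchanged at the $j$-th break, the Newton slopes are $\pm(d-j)$, the variety $Y$ is a point, and the section is a tower of $j-1$ affine lines over $\mathbb{G}_m$.

\begin{thebibliography}{99}

\bibitem{Ba} M.~Ba\v{c}\'ak. \emph{Convex analysis and optimization in Hadamard spaces}. De Gruyter, 2014.

\bibitem{BC} S.~Bartling and R.~\c{C}ilo\u{g}lu. Parahoric motivic Hecke categories in equal and mixed characteristic. arXiv:2609.05123.

\bibitem{BS} B.~Bhatt and P.~Scholze. Projectivity of the Witt vector affine Grassmannian. \emph{Invent. Math.} 209, 2017.

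\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier. Affineness of Deligne--Lusztig varieties for minimal length elements. \emph{J. Algebra} 320, 2008.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{BT} F.~Bruhat and J.~Tits. Groupes r\'eductifs sur un corps local, I and II. \emph{Publ. Math. IH\'ES} 41, 1972, and 60, 1984.

\bibitem{CV} M.~Chen and E.~Viehmann. Affine Deligne--Lusztig varieties and the action of $J$. \emph{J. Algebraic Geom.} 27, 2018.

\bibitem{CN} C.~Cornut and M.-H. Nicole. Cristaux et immeubles. \emph{Bull. Soc. Math. France} 144:125--143, 2016.

\bibitem{DM} F.~Digne and J.~Michel. Parabolic Deligne--Lusztig varieties. \emph{Adv. Math.} 257, 2014.

\bibitem{FHI} M.~Fox, B.~Howard and N.~Imai. Rapoport--Zink spaces of type $\GU(2,n-2)$. Preprint, 2023.

\bibitem{Go} U.~G\"ortz. Stratifications of affine Deligne--Lusztig varieties. \emph{Trans. Amer. Math. Soc.} 372, 2019.

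\bibitem{GH10} U.~G\"ortz and X.~He. Dimensions of affine Deligne--Lusztig varieties in affine flag varieties. \emph{Doc. Math.} 15, 2010.

\bibitem{GH15} U.~G\"ortz and X.~He. Basic loci of Coxeter type in Shimura varieties. \emph{Camb. J. Math.} 3, 2015.

\bibitem{GHN19} U.~G\"ortz, X.~He and S.~Nie. Fully Hodge--Newton decomposable Shimura varieties. \emph{Peking Math. J.} 2, 2019.

\bibitem{GHN24} U.~G\"ortz, X.~He and S.~Nie. Basic loci of Coxeter type with arbitrary parahoric level. arXiv:2006.08838.

\bibitem{HRo} T.~Haines and S.~Rostami. The Satake isomorphism for special maximal parahoric Hecke algebras. \emph{Represent. Theory} 14, 2010.

\bibitem{He} X.~He. Geometric and homological properties of affine Deligne--Lusztig varieties. \emph{Ann. of Math.} 179, 2014.

\bibitem{HN} X.~He and S.~Nie. Minimal length elements of extended affine Weyl groups. \emph{Compos. Math.} 150, 2014.

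\bibitem{HR} X.~He and M.~Rapoport. Stratifications in the reduction of Shimura varieties. \emph{Manuscripta Math.} 152, 2017.

\bibitem{Ko97} R.~E. Kottwitz. Isocrystals with additional structure. II. \emph{Compositio Math.} 109, 1997.

\bibitem{Ko14} R.~E. Kottwitz. $B(G)$ for all local and global fields. arXiv:1401.5728.

\bibitem{Lu} G.~Lusztig. Parabolic character sheaves, I. \emph{Mosc. Math. J.} 4, 2004.

\bibitem{Ni} S.~Nie. Irreducible components of affine Deligne--Lusztig varieties. \emph{Camb. J. Math.} 10, 2022.

\bibitem{NSY} S.~Nie, F.~Schremmer and Q.~Yu. Lifting Deligne--Lusztig reduction and geometric Coxeter type elements. arXiv:2507.18453.

\bibitem{PR} G.~Pappas and M.~Rapoport. Twisted loop groups and their affine flag varieties, with an appendix by T.~Haines and M.~Rapoport. \emph{Adv. Math.} 219, 2008.

\bibitem{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler. Algebraic zip data. \emph{Doc. Math.} 16, 2011.

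\bibitem{SV} F.~Schremmer and E.~Viehmann. Affine Deligne--Lusztig varieties beyond the minute case. arXiv:2511.08879.

\bibitem{Sh1} R.~Shimada. On $\mathbb{J}$-strata with parahoric stabilizers in affine Deligne--Lusztig varieties. arXiv:2606.03062.

\bibitem{Sh2} R.~Shimada. The Bruhat--Tits stratification and the $\mathbb{J}$-stratifications of affine Deligne--Lusztig varieties. arXiv:2612.40249.

\bibitem{VW} I.~Vollaard and T.~Wedhorn. The supersingular locus of the Shimura variety of $\GU(1,n-1)$ II. \emph{Invent. Math.} 184, 2011.

\bibitem{Zh} X.~Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. \emph{Ann. of Math.} 185, 2017.

\end{thebibliography}

\end{document}
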